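\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{THM}{Theorem}
\newtheorem{COR}[THM]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\D{\mathbb D}
\def\PP{\mathbb P}
\def\F{\mathcal F}
\def\G{\mathcal G}
\def\L{\mathcal L}
\def\Y{\mathcal Y}
\def\Hol{\mathcal P}
\def\eps{\varepsilon}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Kod}{Kod}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[Foliations with a non-amenable invariant current]{On the structure of codimension 1 foliations with a non-amenable invariant current}
\author{Claude}
\date{Autonomous unpublished manuscript}

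\begin{abstract}
Touzet proved that a codimension $1$ foliation on a projective manifold, whose (logarithmic) conormal bundle is pseudoeffective but not abundant, comes from an irreducible quotient of a polydisk. We replace the positivity assumption by one of its dynamical consequences: the foliation preserves a non-amenable transverse measure of full support. Nothing is assumed about the conormal bundle, the singularities or the regularity of the measure. The same conclusion holds, with exactly one additional family, which comes from Riccati foliations with unitary monodromy.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let us first fix some notation. Throughout, $X$ is a connected complex projective manifold of dimension $n\geq2$, and $\F$ is a possibly singular codimension $1$ holomorphic foliation on $X$, defined by $\omega\in H^0(X,\Omega^1_X\otimes N_\F)$. An {\bf invariant current} is a closed positive $(1,1)$ current $T$ with $T\wedge\omega=0$. It induces a holonomy invariant measure on transversals. We call $T$ {\bf amenable} if the relation ``to lie on the same leaf'' on a complete transversal is, outside a null set, an increasing union of Borel equivalence relations with finite classes. For instance, all invariant currents are amenable when $\F$ is defined by a closed rational $1$-form.

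There are two classical sources of non-amenable invariant currents.
\begin{enumerate}
\item Let $\Gamma\subset(\Aut\D)^N$, $N\geq2$, be an irreducible lattice. Each coordinate of the polydisk defines a {\bf tautological foliation} on $\D^N/\Gamma$, which preserves the Poincar\'e metric of that factor.
\item Call a Riccati foliation {\bf unitary} if it has regular singularities and its monodromy group is conjugate to a dense subgroup of $PSU(2)$. Such a foliation preserves the round metric on the fibers.
\end{enumerate}

The first family is related to positivity. If $N_\F^*$ is pseudoeffective, a theorem of Demailly \cite{De} yields an invariant current $\frac{i}{\pi}e^{2\varphi}\omega\wedge\overline\omega$ with $\varphi$ plurisubharmonic ({\it psh}). Starting from it, Touzet \cite[Theorems 1 and 2]{To} proved the following. Let $H$ be a possibly empty invariant normal crossing divisor, and assume that
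\begin{equation}\tag{$*$}\label{star}
N_\F^*\otimes\mathcal O(H)\ \text{ is pseudoeffective and }\ \Kod\big(N_\F^*\otimes\mathcal O(H)\big)=-\infty .
\end{equation}
Then $\F$ is the pull-back of a tautological foliation. Under \eqref{star}, the foliation has a non-amenable invariant current of full support (see \S\ref{ss:psef}). Our main result is that this property is enough.

\begin{THM}\label{main}
Let $\F$ be a codimension $1$ foliation on a projective manifold $X$. Assume that $\F$ has a non-amenable invariant current $T$ with $\Supp T=X$, or more generally one giving no mass to the boundary of $\Supp T$. Then exactly one of the following holds.
\begin{enumerate}
\item $\F=\Psi^*\G$, where $\Psi:X\dashrightarrow\D^N/\Gamma$ is a rational map, $N\geq2$, $\Gamma$ is an irreducible lattice and $\G$ is a tautological foliation.
\item $\F$ is the pull-back by a rational map of a unitary Riccati foliation, whose base is a curve or a polydisk Shimura orbifold.
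\end{enumerate}
\end{THM}

The transverse measure may a priori be singular, and no curvature condition is imposed. Positivity becomes a conclusion.

\begin{COR}\label{coro}
Condition \eqref{star} holds on some smooth birational model of $(X,\F)$ if and only if $\F$ has a non-amenable invariant current of full support and is not as in case {\rm(2)}.
\end{COR}

\begin{remark}
Case (2) cannot be omitted. Take the suspension of a representation of a compact surface group with dense image in $PSU(2)$. The round metric gives an invariant current of full support, which is non-amenable by \cite{Zi}. There is no invariant curve, and $N^*_\F$ has degree $-2$ on the fibers.
\end{remark}

The global part of the proof is the following algebraization theorem.

\begin{THM}\label{alg}
Let $V\subset X\setminus\Sing\F$ be a non empty saturated open set in which every leaf is dense. Assume that $\F_{|V}$ has a holomorphic transverse projective structure, and a smooth invariant transverse metric whose area form $\theta$ has finite mass in $X$. Then $\F$ is transversely projective on $X$.
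\end{THM}

Here $V$ is open for the usual topology, and nothing is assumed about its boundary.

\medskip
The proof of Theorem \ref{main} has four steps. In Section \ref{s:rich} we run a random walk along the leaves. Its Lyapunov exponent vanishes because the measure is invariant, and its return probabilities decay exponentially by non-amenability. This produces non trivial holonomy maps which tend to the identity on a fixed disk and lie in a second derived group. In Section \ref{s:metric} we extract vector fields from these maps. They force the measure to be, on some open set, the area of a metric of constant curvature. In Section \ref{s:alg} we prove Theorem \ref{alg}, by showing that the Schwarzian derivative of the developing map is an algebraic function. In Section \ref{s:end} we conclude with the classification of transversely projective foliations by Loray, Pereira and Touzet \cite{LPT}, which builds on the work of Corlette and Simpson \cite{CS}.

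\medskip
Let us compare with earlier work.
\begin{itemize}
\item Transversely hyperbolic foliations are studied further in \cite{LPRT}, and Touzet's theorem is extended to compact K\"ahler manifolds in \cite{PRT}. There the transverse structure is given, or is obtained from pseudoeffectiveness.
\item For \emph{regular} foliations, Touzet \cite{To2} derives an invariant metric from a diffuse invariant measure by a cohomological argument. For singular foliations, the existence of diffuse invariant currents is studied in \cite{Re} and appears among the problems of \cite{DS}.
\item The idea of playing entropy against the Lyapunov exponent to detect non-discreteness is known; see \cite{DDK} and its references. The use of commutators, and of vector fields in the closure of a pseudogroup, follows \cite{Gh,Na,LR}. The dimension count of Section \ref{s:alg} is that of Siegel and Andreotti \cite{An}, with an estimate along the leaves in place of pseudoconcavity.
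\end{itemize}

We do not classify amenable currents. We also do not know whether the assumption on the support can be removed. It is used only in Section \ref{s:metric}.

\section{Invariant currents and amenability}

Choose a countable atlas of flow boxes of $X\setminus\Sing\F$. Let $\Sigma$ be the disjoint union of their transverse disks, $\Hol$ the holonomy pseudogroup on $\Sigma$, and $\mathcal R$ its orbit relation. An invariant current defines a $\Hol$-invariant Radon measure $\mu$ on $\Sigma$. Amenability of a Borel equivalence relation with countable classes is defined as in the introduction. We need the following facts.

\begin{enumerate}
\item[(A1)] An increasing union of amenable relations is amenable \cite{CFW,KM}.
\item[(A2)] A relation is amenable if some countable-to-one Borel map sends each class into an orbit of a Borel action of a countable virtually solvable group \cite{CFW,KM}.
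\item[(A3)] Suppose that a measure preserving Borel graph of bounded degree, on a space of finite measure, generates a non-amenable relation. Then there are a set $A$ of positive measure and $c>0$ such that, in the graph induced on $A$, every finite set $F$ satisfies $|\partial F|\geq c|F|$ \cite{Ka,El}. If loops are added to make this graph $m$-regular, its adjacency operator on $\ell^2(A)$ has norm less than $m$, by Cheeger's inequality \cite{Do}.
\end{enumerate}

\begin{lemma}\label{solvable}
Assume that outside a hypersurface $H$, the foliation $\F$ is defined by local first integrals which differ by elements of a countable virtually solvable subgroup of $PSL(2,\C)$. Then every invariant current is amenable.
\end{lemma}

\begin{proof}
The leaves contained in $H$ account for a countable subset of $\Sigma$, on which $\mathcal R$ is amenable. The other leaves stay connected when $H$ is removed. Apply (A2) to a Borel choice among countably many local first integrals.
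\end{proof}

We write $D(x,r)$ for a coordinate disk, and $D_r=D(0,r)$.

\section{Holonomy close to the identity}\label{s:rich}

In this section $\mu$ is any invariant Radon measure.

\begin{definition}\label{rich}
Let $\Delta\Subset\Sigma$ be a disk, rescaled to be the unit disk, and put $\|h\|=\sup_\Delta|h-\id|$. We call $\Delta$ {\bf rich} if, for every $\delta>0$, there are a finite set $S\subset\Hol$ and words $c_i$ in the letters $S\cup S^{-1}$, of lengths $N_i\to\infty$, such that:
\begin{enumerate}
\item the letters and all initial segments of the $c_i$ define maps on $\Delta$ of norm at most $\delta$;
\item each $c_i$ lies in the second derived subgroup of the free group on $S$;
\item $0<\|c_i\|\leq N_i^{-4}$.
\end{enumerate}
\end{definition}

\begin{prop}\label{richexists}
Let $Y\subset\Sigma$ be an invariant open set on which $\mathcal R$ is not amenable. Then $Y$ contains a rich disk.
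\end{prop}

The proof occupies the rest of the section.

\subsection{A random walk}
By (A1) and (A3) we find a set $A\subset Y$ with $0<\mu(A)<\infty$, and a finite alphabet $\mathcal A$ with an involution $a\mapsto\bar a$, with the following properties.
\begin{itemize}
\item To each letter correspond a map $g_a\in\Hol$ and a Borel set $A_a\subset A$, relatively compact in the domain of $g_a$. We have $g_{\bar a}=g_a^{-1}$ and $g_a(A_a)=A_{\bar a}$.
\item Each point of $A$ lies in exactly $m$ of the sets $A_a$.
\item The operator $M$ on $\ell^2(\Sigma)$ which sums the moves $y\mapsto g_a(y)$, $y\in A_a$, has norm less than $m$.
\end{itemize}
A move $y\mapsto g_a(y)$ which is defined, but with $y\notin A_a$, is called \emph{illegal}. Words are read from left to right, $h_w$ is the map defined by $w$, and $\bar w$ is the reversed word with barred letters.

The operator $M'$ which sums the illegal moves has norm at most $|\mathcal A|$. Fix $0<t<1$ with $\|M+tM'\|<m$. The number of words of length $N$ leading from a given point to itself with at most $2\gamma N$ illegal moves is at most
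\begin{equation}\label{count}
t^{-2\gamma N}\|M+tM'\|^N\leq(me^{-20\eps})^N,
\end{equation}
where $\gamma,\eps>0$ are chosen small enough. They are fixed from now on.

Start at $x_0\in A$ and choose at each step one of the $m$ legal letters uniformly at random. We obtain letters $a_1,a_2,\dots$ and points $x_s=h_s(x_0)$, where $h_s=g_{a_s}\circ\dots\circ g_{a_1}$. The measure $\mu_{|A}$ is stationary. If $A'\subset A$ is invariant by the walk, then $\sum_a\int_{A_a\cap A'}\log|g_a'|\,d\mu=0$, since the terms $a$ and $\bar a$ cancel. The ergodic theorem therefore gives, almost surely,
\begin{equation}\label{exponent}
\max_{s\leq\ell}\big|\log|h_s'(x_0)|\big|\leq\eps\ell\qquad\text{for large }\ell.
\end{equation}
The $g_a''/g_a'$ are bounded near $\overline{A_a}$. By induction on $s\leq\ell$, \eqref{exponent} implies that $h_s$ is defined on $D(x_0,e^{-2\eps\ell})$ and satisfies there
\begin{equation}\label{distortion}
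h_s'/h_s'(x_0)=1+O(\ell e^{-\eps\ell}).
\end{equation}

Put $d(y,a,r)=\sup_{r'\leq r}\mu(D(y,r')\setminus A_a)/\mu(D(y,r'))$. By the Besicovitch density theorem, it decreases to $0$ with $r$ for almost every $y\in A_a$. Applying the ergodic theorem for each fixed $r$, we get almost surely
\begin{equation}\label{density}
\frac1\ell\sum_{s=1}^\ell d(x_{s-1},a_s,e^{-\eps\ell})\leq 8^{-13}\gamma\qquad\text{for large }\ell.
\end{equation}

Fix a point $x_0$ from which these statements hold almost surely, and such that $\mu(D(x_0,r))\geq r^3$ for small $r$. Almost every point of $A$ will do. For large $\ell$, at least $m^\ell/2$ legal words of length $\ell$ from $x_0$ satisfy \eqref{exponent} and \eqref{density}. The lower bound on $\mu$ also provides $r\in[e^{-4\eps\ell},e^{-3\eps\ell}]$ with
$$\mu(D(x_0,4r))\leq8^{13}\mu(D(x_0,r/2)).$$
For such a word $w$, let $b_w(y)$ be the number of illegal moves made by $w$ from $y$. By \eqref{distortion},
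$$h_s(D(x_0,r))\subset D(x_s,2r|h_s'(x_0)|)\subset h_s(D(x_0,4r)).$$
Since $h_s$ preserves $\mu$, \eqref{density} gives
\begin{equation}\label{illegal}
\int_{D(x_0,r)}b_w\,d\mu\leq\gamma\ell\,\mu(D(x_0,r/2)).
\end{equation}

Sort these words by the value of $h_w(x_0)$ up to $e^{-6\eps\ell}$, and of $\log h_w'(x_0)$ up to $1/\ell$. There are at most $e^{13\eps\ell}$ classes, so one class $W_0$ has at least $(me^{-14\eps})^\ell$ elements. Rescale $D(x_0,r)$ to be $D_1$, and let
$$W_1=\{w\bar w' : w,w'\in W_0\}.$$
By \eqref{distortion}, the maps defined by $W_1$ exist on $D_1$. They are as close to the identity there as we wish, if $\ell$ is large.

\subsection{Iteration}
Set $r_j=\frac12+\frac1{4j}$, $\eta_j=r_j-r_{j+1}$ and $\delta_j=16^{-j}/100$, so that $\delta_j\leq\eta_j/100$. We construct sets $W_j$ of words of length $2^j\ell$ such that $|h_w-\id|\leq\delta_j$ on $D_{r_j}$ for $w\in W_j$. This holds for $W_1$.

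Suppose that $W_j$ is given. On $D_{r_{j+1}}$, the functions $h_w-\id$ are bounded by $\delta_j$ and are $(\delta_j/\eta_j)$-Lipschitz. Round their values on a net of $O(\eta_j^{-2})$ points. This splits $W_j$ into at most $\exp(Cj^4)$ classes of diameter at most $\delta_{j+1}/2$ on $D_{r_{j+1}}$, where $C$ is absolute. Let $W_{j+1}$ consist of the words $w\bar w'$ with $w,w'$ in a largest class. For $y\in D_{r_{j+1}}$ we have $|h_{w'}'-1|\leq1/10$ on $D(y,\eta_j/2)$. Hence $h_w(y)=h_{w'}(y')$ with $|y'-y|\leq\delta_{j+1}$, as required. The same description gives, by induction on $i\geq j$:
\begin{equation}\label{segments}
\parbox{0.85\textwidth}{if $w\in W_i$ is read as a word in the letters $W_j^{\pm1}$, its initial segments move the points of $D_{r_i}$ by at most $\delta_j+\dots+\delta_i\leq2\delta_j$.}
\end{equation}
Each step decreases $\log|W_j|/(2^j\ell)$ by at most $Cj^4/(2^j\ell)$. The total loss is at most $\eps$ if $\ell$ is large, and we now fix such an $\ell$.

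We modify the construction along a sequence $j_1<j_2<\cdots$. When forming $W_{j_{k+1}}$, we refine the classes by the exponent sums in the letters of $W_{j_k}$, which are treated as free generators. The words of $W_{j_{k+1}}$ then have all these exponent sums equal to zero. The refinement multiplies the number of classes by at most $(2^{j_{k+1}}+1)^{|W_{j_k}|}$. If the sequence grows fast enough, the additional total loss is at most $\eps$. Thus
\begin{equation}\label{many}
|W_j|\geq(me^{-16\eps})^{2^j\ell}.
\end{equation}

Let $w\in W_j$ and $N=2^j\ell$. The word $w$ consists of $2^j$ blocks, each a word of $W_0$ or the reverse of one. A reversed move is legal exactly when the original move is. By \eqref{illegal}, \eqref{segments} and the invariance of $\mu$,
$$\int_{D_{1/2}}b_w\,d\mu\leq\gamma N\mu(D_{1/2}).$$
So $b_w\leq2\gamma N$ on at least half of $D_{1/2}$. Integrating \eqref{count} over $D_{1/2}$, we see that at most $2(me^{-20\eps})^N$ words of $W_j$ induce the identity. By \eqref{many}, $W_j$ contains a word with $h_w\neq\id$ for every large $j$.

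The disk $D_{1/2}$ is therefore rich: take $S=W_{j_k}$ with $k$ large, and non trivial $c_i\in W_i$ for large $i\geq j_{k+2}$. It lies in $Y$ if $\ell$ was chosen large enough. \qed

\section{Existence of an invariant metric on an open set}\label{s:metric}

\begin{prop}\label{metric}
Let $\Delta$ be a rich disk contained in $\Supp\mu$. Then $\Delta$ contains a disk in which every orbit is dense, and on which $\mu$ is the area of a smooth conformal metric of constant curvature.
\end{prop}

\subsection{Limit vector fields}
A {\bf limit field} is a non zero holomorphic vector field on a subdisk of $\Delta$, of the form $\xi=\lim p_i(h_i-\id)$ with $h_i\in\Hol$ and integers $p_i\to\infty$. By Euler's method, $h_i^{\lfloor tp_i\rfloor}\to\exp(t\xi)$ for small real $t$. So the real flow of $\xi$ preserves $\mu$ and the closures of the orbits. Limit fields are sent to limit fields by $\Hol$.

We shall use the following consequence of richness:
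\begin{equation}\label{notaffine}
\parbox{0.85\textwidth}{no subdisk of $\Delta$ has a coordinate in which all the elements of $\Hol$ acting inside it are locally affine.}
\end{equation}
Indeed, the affine group is metabelian. For small $\delta$, the words $c_i$ would be the identity near the center of the subdisk, and hence on $\Delta$.

\begin{lemma}\label{onefield}
Proposition \ref{metric} holds if there is a limit field.
\end{lemma}

\begin{proof}
Restrict the field $\xi$ to a small disk where it does not vanish, and apply \eqref{notaffine} to its flow coordinate. We find $g\in\Hol$ such that $g^*\xi/\xi$ is not constant, so it is not real at some point $y$. The flows of $\xi$ and $g^*\xi$ are locally transitive near $y$, hence all orbits are dense there. Invariance by the two flows says that the distribution $\mathfrak m=\mu/dA$ satisfies $d\mathfrak m=\mathfrak m\alpha$ for a real analytic $1$-form $\alpha$. As $y\in\Supp\mu$, $\mathfrak m$ is a positive analytic function. The flows preserve the metric $\mathfrak m|dz|^2$, so its curvature is constant.
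\end{proof}

For the rest of the section we assume that {\bf there is no limit field}, and we seek a contradiction.

\subsection{Fixed points}

\begin{lemma}\label{free}
If $g\in\Hol$ fixes a point of $\Delta$ with multiplier $\lambda$, and $|\lambda-1|\leq1/100$, then $g$ is the identity near this point.
\end{lemma}

\begin{proof}
Suppose not, and take the fixed point as origin. A non trivial germ with $|\lambda|\neq1$ or $\lambda=1$ has an open set with infinitely many disjoint images in a compact part of $\Delta$. This is impossible, since $\mu$ is locally finite and charges every open set. Hence $|\lambda|=1$ and $\kappa:=|\lambda-1|>0$.

If all the letters of a set $S$ of Definition \ref{rich} fixed $0$, the $c_i$ would fix $0$ with multiplier $1$. We have just excluded this. So there are maps $h\in\Hol$, arbitrarily close to the identity on $\Delta$, with $h(0)\neq0$.

\smallskip\noindent\emph{Translations at all scales.}
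Suppose that $k\in\Hol$ has $k(0)=t\neq0$ and $|\log k'|\leq\eta$ on $D_{1000|t|}$, with $\eta$ and $|t|$ small in terms of $g$. Then $k_+=gkg^{-1}k^{-1}$ is defined on $D_{20|t|}$, and
$$k_+(0)=(\lambda-1)t+O\big((\eta+|t|)|t|\big).$$
On that disk, $\log k_+'$ equals, up to $O(|t|)$, the difference of two values of $\log k'$ at points of $D_{25|t|}$. Cauchy's estimate gives $|\log k_+'|\leq\eta/10+O(|t|)$.

Iterate this from $k_0=h$. We obtain $k_j\in\Hol$ and $t_j=k_j(0)$ with
$$\frac\kappa2\leq\frac{|t_j|}{|t_{j-1}|}\leq\frac1{50},\qquad |\log k_j'|\leq\eta_j\ \text{ on }D_{20|t_{j-1}|}.$$
The sum $\sum_j(\eta_j+|t_j|)$ is as small as we wish, if $h$ is close enough to the identity.

\smallskip\noindent\emph{Regularity of $\mu$.}
Fix $I$ such that $1,\lambda,\dots,\lambda^I$ is $\frac1{100}$-dense in the unit circle. On $D_{10|t_{j-1}|}$, the maps $g^ik_jg^{-i}$, $0\leq i\leq I$, are close to the translations by $\lambda^it_j$. If $2|t_j|\leq|y|\leq2|t_{j-1}|$, one of them decreases $|y|$ by at least $|t_j|/2$. After at most $8/\kappa$ such moves we are in $D_{2|t_j|}$.

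So for every $y\in D_{2|t_0|}$ and $j\geq1$ there is $\phi\in\Hol$ with $\phi(y)\in D_{2|t_j|}$ and $|\log\phi'|\leq1/10$ on $D(y,8|t_j|)$. It follows that
$$\mu(D(y,|t_j|))\leq\mu(D_{4|t_j|})\leq\mu(D(y,8|t_j|)).$$
Integrating in $y$ with respect to area, we see that $\mu(D_{4|t_j|})$ is comparable to $|t_j|^2$. Hence $\mu$ is comparable to Lebesgue measure on some disk $D_r$. The elements of $\Hol$ acting inside $D_r$ therefore have derivatives bounded by a constant $C\geq1$.

\smallskip\noindent\emph{A limit field.}
Let $h\neq\id$ tend to the identity, and put $s=r/(4C)$. Let $p$ be the first integer with $\sup_{D_s}|h^p-\id|>s/100$. By the bound on derivatives, the iterates $h^k$, $k\leq p$, send $D_{2s}$ into $D_r$. For $k<p$ we have $|(h^k)'-1|\leq1/25$ on $D_{3s/4}$. Summing the differences $h^k\circ h-h^k$ gives
$$|h^q-\id|\geq\tfrac q2\,|h-\id|\quad\text{on }D_{s/2},\qquad q\leq p.$$
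So $p$ is finite and $p(h-\id)$ stays bounded on $D_{s/2}$, while $p\to\infty$. Along a subsequence, $p(h-\id)\to\xi$, and $h^p$ converges on $D_{2s}$ to a map other than the identity. This map equals $\exp\xi$ near $0$, so $\xi\neq0$. This is a contradiction.
\end{proof}

Consequently, if $h_i\neq\id$ tend to the identity on a disk in $\Delta$, the functions $f_i=h_i-\id$ eventually have no zero on any given compact subset. Harnack's inequality then applies to $-\log|f_i|$.

\begin{lemma}\label{nocover}
There are no disks $\Delta_1\Subset\Delta_2\Subset\Delta$ such that the orbit of every point of $\overline{\Delta_2}$ meets $\Delta_1$.
\end{lemma}

\begin{proof}
Take $h_i=\id+f_i\to\id$ on $\Delta$ with $f_i\neq0$, and put $\alpha_i=df_i/f_i$. We claim that for every $g\in\Hol$ acting inside $\Delta$, the forms $g^*\alpha_i-\alpha_i$ are locally uniformly bounded.

Fix $y$ in the domain of $g$, drop the index, and write $g^{-1}hg=\id+\tilde f$. Then $\tilde f=(1+o(1))(f\circ g)/g'$, so we must bound $d\log(\tilde f/f)$ near $y$. By Harnack's inequality, $\log|f(y)|$ and $\log|\tilde f(y)|$ are comparable. Suppose that $|f(y)|\leq|\tilde f(y)|$, the other case being symmetric. Let $p$ be the integer part of $|\tilde f(y)/f(y)|$. On a small fixed disk around $y$, Harnack's inequality gives $p|f|\leq|\tilde f(y)|^{1/2}\to0$. So $h^p-\id=(1+o(1))pf$ on a smaller disk.

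The function $Q=\tilde f/(h^p-\id)$ is holomorphic, has no zero, and satisfies $1/2\leq|Q(y)|\leq3$. By Lemma \ref{free}, either it omits the value $1$ or it is identically $1$. Schottky's theorem bounds $Q$ and $1/Q$ near $y$, which proves the claim.

Assume that $\Delta_1,\Delta_2$ exist, and put $M_i=\sup_{\Delta_2}|\alpha_i|$. By compactness and the claim, $M_i\leq C\sup_{\Delta_1}|\alpha_i|+C$. If $M_i$ is bounded, suitable multiples of the $f_i$ subconverge to a limit field. Otherwise $\alpha_i/M_i$ subconverges to a non zero holomorphic $1$-form on $\Delta_2$, invariant by $\Hol$. A local primitive of it contradicts \eqref{notaffine}.
\end{proof}

\subsection{End of the proof of Proposition \ref{metric}}
Identify $\Delta$ with $D_1$ and put $\tau=1/100$. Choose $\rho>0$ so small that every positive harmonic function $u$ on $D_{1/2}$ satisfies $|u/u(0)-1|\leq4^{-7}\tau$ on $D_{8\rho}$. Take $S$ and $c_i$ as in Definition \ref{rich} with $\delta=\rho/2$. We write $c=c_i$, $N=N_i$ and $\eps=|c(0)|$, and let $i\to\infty$. Thus $0<\eps\leq N^{-4}$. We shall construct a coordinate in which $S$ is affine up to an error much smaller than $\eps$.

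Define $h_0=c,h_1,\dots$ and $\eps_l=|h_l(0)|$ as follows. If, for some $g\in S$, the commutator $k$ of $h_l$ and $g^{-1}h_lg$ has $|k(0)|\geq\eps_l^4$, put $h_{l+1}=k$. Stop when there is no such $g$, or when $l=7$. All the $h_l$ and these commutators tend to the identity on $D_{1/2}$. By the choice of $\rho$, we have on $D_{8\rho}$
\begin{equation}\label{harnack}
\eps^{\tau}\leq|h_l-\id|/\eps_l\leq\eps^{-\tau}.
\end{equation}
A commutator is quadratically small, so $\eps_{l+1}\leq\eps_l^{3/2}$.

Let $h=\id+f$ be the last term of the chain, and $e=|f(0)|$. Put $\xi=f-ff'/2$, viewed as a vector field. Then $h=\exp\xi+O(e^{3(1-\tau)})$ on $D_{7\rho}$, and $\xi'/\xi=O(|\log e|)$ there. For $g\in S$ put $\tilde h=g^{-1}hg$ and $\tilde\xi=g^*\xi$. We claim that
\begin{equation}\label{proportional}
\big(\log(\tilde\xi/\xi)\big)'=O(\eps^{3/2})\quad\text{on }D_{2\rho}.
\end{equation}

\smallskip\noindent\emph{First case: the chain stops before $l=7$.}
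By Harnack's inequality, $h\tilde h-\tilde hh=O(e^{4(1-\tau)})$ on $D_{6\rho}$. With $B=\xi'\tilde\xi-\xi\tilde\xi'$, Taylor expansion gives
$$h\circ\tilde h-\tilde h\circ h=B+\tfrac12\big((\xi+\tilde\xi)B\big)'+O(e^{4(1-\tau)}).$$
We start from $B=O(e^{2(1-\tau)})$ and use this identity twice, with Cauchy's estimates. This yields $B=O(e^{4(1-\tau)})$ on $D_{2\rho}$. Dividing by $\xi\tilde\xi$ gives \eqref{proportional}.

\smallskip\noindent\emph{Second case: $l=7$.}
Here $e\leq\eps^{17}$. Suppose that at some $y\in D_{3\rho}$ the real lines spanned by $\xi(y)$ and $\tilde\xi(y)$ make an angle of at least $e^{1/10}$. If $|y'-y|$, $|a\xi(y)|$ and $|b\tilde\xi(y)|$ are at most $e^{1/2}$, with $a,b$ integers, then
$$h^a\tilde h^b(y')=y'+a\xi(y)+b\tilde\xi(y)+O(e|\log e|).$$
These vectors $a\xi(y)+b\tilde\xi(y)$ are $O(e^{1-\tau})$-dense in the disk of radius $e^{3/5}/2$. So every orbit starting in $\overline{D(y,e^{2/3})}$ meets $D(y,e^{3/4})$, contrary to Lemma \ref{nocover}. Hence the harmonic function $\arg(\tilde\xi/\xi)$ stays within $e^{1/10}$ of a constant on $D_{3\rho}$. This gives \eqref{proportional}.

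\smallskip
Now let $\zeta(z)=\xi(0)\int_0^zdz/\xi$. By \eqref{harnack}, $|\zeta'|^{\pm1}=O(\eps^{-\tau})$. By \eqref{proportional}, $g^*d\zeta=\lambda_g(1+O(\eps^{3/2}))\,d\zeta$ for some constants $\lambda_g$. Thus there are affine maps $A_g$ with linear parts $\lambda_g$, and with $A_{g^{-1}}=A_g^{-1}$, such that
$$\zeta\circ g=A_g\circ\zeta+O(\eps^{3/2-5\tau})\quad\text{on }D_\rho,\qquad g\in S\cup S^{-1}.$$
Let $w$ be an initial segment of $c$, and $\lambda_w$ the product of the corresponding linear parts. At $0$ we have $w^*d\zeta=\lambda_w(1+O(N\eps^{3/2}))\,d\zeta$. As $w$ is close to the identity, $|\lambda_w|^{\pm1}=O(\eps^{-2\tau})$. The product of the $A_g$ along $c$ is the identity, because $c$ lies in the second derived subgroup. Adding up the errors,
$$\zeta(c(0))=O(N\eps^{3/2-7\tau})=O(\eps^{5/4-7\tau})=o(\eps).$$
But $|\zeta(c(0))|\sim|c(0)|=\eps$. This contradiction shows that a limit field exists, and Lemma \ref{onefield} applies. \qed

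\section{Algebraization of the transverse structure}\label{s:alg}

In this section we prove Theorem \ref{alg}. Since $V$ is saturated and $\theta$ has finite mass, the extension of $\theta$ by zero is a closed positive current on $X$, by the Skoda--El Mir theorem.

\subsection{Projective triples}
The foliation $\F$ is transversely projective when there are rational $1$-forms $\omega_0,\omega_1,\omega_2$, with $\omega_0$ defining $\F$, such that
\begin{equation}\label{triple}
d\omega_0=\omega_0\wedge\omega_1,\qquad d\omega_1=2\omega_0\wedge\omega_2,\qquad d\omega_2=\omega_1\wedge\omega_2 .
\end{equation}
Fix $\omega_0$ and a rational vector field $\xi$ with $\omega_0(\xi)=1$. In this section primes denote derivatives along $\xi$. If $f$ is a local distinguished first integral on $V$, then
$$\sigma=(f''/f')'-\tfrac12(f''/f')^2$$
does not depend on $f$. It is a meromorphic function on the connected set $V$, with poles in an algebraic hypersurface. Using $\omega_0=df/f'$, one checks that
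$$\omega_0,\qquad\omega_1=L_\xi\omega_0,\qquad\omega_2=\tfrac12(L_\xi^2\omega_0+\sigma\omega_0)$$
satisfy \eqref{triple} on $V$.

The first two equations do not involve $\sigma$. The third is an inhomogeneous linear differential equation for $\sigma$ with rational coefficients. If $\sigma$ is algebraic over $\C(X)$, its normalized trace is a rational solution of this equation. So {\bf it suffices to prove that $\sigma$ is algebraic over $\C(X)$}.

\subsection{Reduction to dimension 2}
Embed $X$ in a projective space and consider its linear sections of dimension $2$. Apply Seidenberg's reduction of singularities \cite{Br2} to the generic section, and spread it out. We obtain a smooth projective family of surfaces $\Y\to B$ over a Zariski open subset of a Grassmannian, and a dominant morphism $\pi:\Y\to X$. When $n=2$, the base is a point.

Let $\L$ be the foliation by curves cut out by $\pi^*\F$ on the fibers $\Y_b$. We shrink $B$ so that the singular set of $\L$ is finite and \'etale over $B$. We may also assume that each of its components consists either of non degenerate singularities of the fibers, or of saddle-nodes.

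Let $Z\subset\Y$ be a hypersurface outside which $\pi$ is a submersion into $X\setminus\Sing\F$ and the fibers are transverse to $\pi^*\F$. Let $V'$ be the saturation of $\pi^{-1}(V)\setminus Z$ by the leaves of $\L$. A leaf which is not contained in $Z$ meets it in a discrete set. Hence $V'\setminus Z=\pi^{-1}(V)\setminus Z$, and both $\theta$ and the projective structure extend to $V'$ along the leaves.

Fix a K\"ahler form $\Omega$ on $\Y$, and put $V_b=V'\cap\Y_b$ and $m(b)=\int_{V_b}\theta\wedge\Omega$. The function $m$ is locally integrable on $B$, because a closed positive $(1,1)$ current has a pull-back by the dominant map $\pi$. When $m(b)<\infty$, the form $\mathbf 1_{V_b}\theta$ is a closed positive current on $\Y_b$.

Let $J$ be the bundle of $3$-jets of sections of $N_{\pi^*\F}$, and $E=\bigwedge^3J$. On $V'$ we set
$$\psi=j^3(\partial_f)\wedge j^3(f\partial_f)\wedge j^3(f^2\partial_f).$$
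This holomorphic section of $E$ does not depend on $f$, since $PSL(2,\C)$ acts on its Lie algebra with determinant $1$.

Lift $\xi$ to a rational vector field on $\Y$. In the frame $\xi$, the three sections form the vector $y=(1,f,f^2)/f'$. It satisfies $y'''+2\sigma y'+\sigma'y=0$ and $\det(y,y',y'')=2$. So $\sigma=-\frac14\det(y,y''',y'')$ is the value on $\psi$ of a rational section of $E^*$. Thus
\begin{equation}\label{sigma}
\sigma\circ\pi=\ell_1(\psi)/\ell_0,
\end{equation}
where $\ell_0$ is a non zero section of a line bundle $L$ on $\Y$, and $\ell_1$ is a section of $E^*\otimes L$.

Choose smooth metrics on these bundles, and put $\Phi=\log(1+|\psi|^2)$. Let $v$ be a local generator of $\L$, near a regular or singular point. Its flow preserves $\pi^*\F$, acts linearly on $E$, and fixes $\psi$. In a local frame, therefore, $v(\psi)=A\psi$ with $A$ a holomorphic matrix. It follows that
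\begin{equation}\label{ode}
|v\Phi|+|v\bar v\Phi|\leq C\quad\text{on }V',\ \text{locally uniformly on }\Y .
\end{equation}

\subsection{Integration along the leaves}
Fix a compact set $K\subset B$. For $C_0$ large, the form $\nu=dd^c\Phi+C_0\Omega$ is positive on the part of $V'$ over $K$.

\begin{lemma}\label{stokes}
There is a constant $C$ such that, for $b\in K$ with $m(b)<\infty$:
\begin{enumerate}
\item $\int_{V_b}\nu\wedge\theta\leq Cm(b)$;
\item if $w$ is a bounded Borel function on $V_b$ with $dd^cw+\nu\geq0$ on almost every leaf, then $\int_{V_b}(dd^cw+\nu)\wedge\theta=\int_{V_b}\nu\wedge\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $V_b$ is saturated, we may integrate by parts plaque by plaque with a partition of unity. Only the singular points need to be cut off.

The current $\mathbf 1_{V_b}\theta$ is diffuse, so it vanishes near every saddle-node (\cite{Br1}, \cite[Lemma 4.3]{Re}). Let us recall the reason. The holonomy of the strong separatrix is parabolic, so it preserves no finite diffuse measure near its fixed point. By the sectorial normal form, all leaves close to the singular point, except finitely many, pass close to that separatrix.

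At the other singular points, $|v|$ is comparable to the distance to the point. By Lelong's monotonicity, the mass of the current in a ball of radius $r$ is at most $Cr^2m(b)$.

(1) Let $\chi_r$ vanish on the balls of radius $r$ about the singular points and equal $1$ outside the balls of radius $2r$, with $|d\chi_r|\leq C/r$. By \eqref{ode}, for small $r$,
$$\Big|\int_{V_b}\chi_r\,dd^c\Phi\wedge\theta\Big|=\Big|\int_{V_b} d\chi_r\wedge d^c\Phi\wedge\theta\Big|\leq\frac C{r^2}\,r^2m(b).$$
Let $r\to0$ and use Fatou's lemma.

(2) Near each singular point put $\lambda=\log\|z\|^2$ and $\chi_j=\chi(\lambda/j)$, where $\chi$ increases from $0$ on $(-\infty,-2]$ to $1$ on $[-1,\infty)$. The measure $dd^c\lambda\wedge\theta$ is finite on a punctured ball, by the Lelong--Jensen formula. The measure $d\lambda\wedge d^c\lambda\wedge\theta$ has bounded mass on each dyadic shell. So $dd^c\chi_j\wedge\theta$ has total variation $O(1/j)$, and
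$$\int_{V_b}\chi_j\,dd^cw\wedge\theta=\int_{V_b} w\,dd^c\chi_j\wedge\theta\longrightarrow0 .$$
Monotone convergence finishes the proof.
\end{proof}

\subsection{Propagation of upper bounds}
Let $X^\circ$ be a small Zariski open subset of $X\setminus\Sing\F$, contained in an affine chart, such that $\sigma$ is holomorphic on $V^\circ=V\cap X^\circ$. Consider functions
\begin{equation}\label{poly}
Q_k=\sum_{j=0}^ka_j\sigma^j\not\equiv0,
\end{equation}
where the $a_j$ are polynomials of degree at most $k$ in the affine coordinates. The functions $\varphi_k=\frac1k\log|Q_k|^2$ are {\it psh} on $V^\circ$.

\begin{lemma}\label{propagation}
For a suitable $X^\circ$, the following holds. If a sequence $(\varphi_k)$ is uniformly bounded above on a non empty open subset of $V^\circ$, then it is uniformly bounded above on every compact subset of $V^\circ$.
\end{lemma}

\begin{proof}
Enlarge $Z$ so that it contains $\{\ell_0=0\}$ and $\pi^{-1}(X\setminus X^\circ)$. By \eqref{sigma}, $\ell_0^k\,\pi^*Q_k$ is a holomorphic section of $(L\otimes\pi^*\mathcal O(1))^{k}$ on $V'$. Put
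$$u_k=\tfrac1k\log|\ell_0^k\,\pi^*Q_k|^2-\Phi .$$
Over $K$, each $u_k$ is bounded above, and $dd^cu_k\geq-\nu$ if $C_0$ is large, independently of $k$. On $V'\setminus Z$, the difference $u_k-\varphi_k\circ\pi$ is continuous and does not depend on $k$.

Let $t\in\R$ and $s\geq1$. Take a smooth convex function $\chi$, constant near $-\infty$, with $0\leq\chi'\leq1$ and $\chi''\geq1/(3s)$ on $[t,t+s]$. Then $w=\chi(u_k)$ is bounded, and $dd^cw+\nu\geq\chi''(u_k)\,du_k\wedge d^cu_k$. Lemma \ref{stokes} gives
\begin{equation}\label{energy}
\int_{V_b\cap\{t<u_k<t+s\}}du_k\wedge d^cu_k\wedge\theta\leq Cs\,m(b),
\end{equation}
with $C$ independent of $k$, $s$ and $t$.

Let $O\subset V^\circ$ be the open set of points near which $(\varphi_k)$ is uniformly bounded above. Consider a flow box $U=D\times P\Subset V'\setminus Z$ of $\L$, with plaques $D\times\{p\}$, and choose $K$ to contain its projection. Suppose that $u_k\leq t$ for all $k$ on $D'\times P$, where $D'\subset D$ is a subdisk. The function $\min((u_k-t)^+,s)$ vanishes on $D'\times P$. By Poincar\'e's inequality on the plaques and \eqref{energy}, the integral of its square over $U$ is at most $Cs$. Hence
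$$\operatorname{vol}\big(U\cap\{u_k>t+s\}\big)\leq C/s .$$
So the functions $(\varphi_k^+\circ\pi)^{1/2}$ are bounded in $L^1(U)$. Every positive power of a non negative subharmonic function satisfies the mean value inequality up to a constant (the Hardy--Littlewood lemma, see \cite[\S9]{FS}). Therefore $(\varphi_k\circ\pi)$ is locally uniformly bounded above on $U$, and $\pi(U)\subset O$. This shows that $\pi^{-1}(O)\setminus Z$ is saturated by $\L$ in $V'\setminus Z$.

Every line tangent to $\F$ at a regular point is cut out by a linear section transverse to $\F$. So the map $y\mapsto d\pi(T_y\L)$ from $\Y$ to the projectivized tangent bundle of $\F$ is dominant. We shrink $X^\circ$ so that each of its points $x$ has preimages $y_1,\dots,y_{n-1}\notin Z$ whose directions span $T_x\F$. Through $y_i$ choose a germ of submanifold, saturated by $\L$, which $\pi$ maps biholomorphically onto a neighborhood of $x$. If $x\in V^\circ$, we obtain vector fields near $x$ which span $T\F$ and whose local flows preserve $O$. Hence $O$ is saturated by $\F_{|V^\circ}$.

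The leaves of $V$ are dense, and they stay connected when we remove $X\setminus X^\circ$. As $O$ is open and non empty, $O=V^\circ$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{alg}]
Suppose that $\sigma$ is transcendental over $\C(X)$. Then the functions \eqref{poly} span a space of dimension at least $ck^{n+1}$, with $c>0$. Fix concentric coordinate balls $B_1\subset B_2\Subset V^\circ$ of radii $r$ and $2r$. By linear algebra, some $Q_k\not\equiv0$ vanishes at the center to order $d_k\geq c'k^{1+1/n}$. Normalize it by $\sup_{B_1}\varphi_k=0$. The Schwarz lemma gives
$$\sup_{B_2}\varphi_k\geq(2\log2)\,d_k/k\longrightarrow+\infty ,$$
which contradicts Lemma \ref{propagation}.
\end{proof}

\section{Proof of the main theorem}\label{s:end}

\subsection{Proof of Theorem \ref{main}}
By assumption, $\mathcal R$ is not amenable on the interior of $\Supp\mu$. Propositions \ref{richexists} and \ref{metric} give a transverse disk in which every orbit is dense and $\mu$ is the area of a metric of constant curvature. Let $V$ be its saturation. The holonomy is conformal and preserves $\mu$, so it acts by isometries. These are M\"obius maps in the standard models. Thus $V$ and $\theta=T_{|V}$ satisfy the assumptions of Theorem \ref{alg}, and $\F$ is transversely projective. It has no rational first integral, since its leaves in $V$ are dense in $V$.

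By \cite[Theorem D]{LPT}, at least one of the following holds.
\begin{enumerate}
\item[(a)] The pull-back of $\F$ by a generically finite Galois morphism is defined by a closed rational $1$-form.
\item[(b)] $\F$ is the pull-back of a Riccati foliation over a curve by a dominant rational map $p$.
\item[(c)] $\F$ is the pull-back by a rational map of the Riccati foliation attached to a tautological representation of a polydisk Shimura orbifold $\D^N/\Gamma$.
\end{enumerate}

\smallskip\noindent\emph{Case (a).}
Two closed forms defining the same foliation differ by a first integral, which here must be constant. So the Galois group multiplies the form by constants. Then $\F$ is transversely affine outside a hypersurface, contrary to Lemma \ref{solvable}.

\smallskip
In the other cases, let $\Lambda$ be the monodromy group of the Riccati foliation. It is not virtually solvable, by Lemma \ref{solvable}.

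\smallskip\noindent\emph{Case (b).}
Resolve the indeterminacies of $p$, and let $\Omega$ be a K\"ahler form on the resolution. Then $p_*(\mathbf 1_V\theta\wedge\Omega^{n-2})$ is a non zero absolutely continuous invariant current of the Riccati foliation. It induces a finite $\Lambda$-invariant measure without atoms on a general fiber $\PP^1$. An unbounded sequence of M\"obius maps has a subsequence converging to a constant outside one point, so it cannot preserve such a measure. Hence $\overline\Lambda$ is compact. It is not virtually solvable, so it is conjugate to $PSU(2)$.

The measure is then the round one, and the current has full support. As recalled in the proof of Lemma \ref{stokes}, no saddle-node can appear in the reduction of singularities. This excludes irregular fibers \cite[Chapter 4]{Br2}, so we are in case (2).

\smallskip\noindent\emph{Case (c).}
The Riccati foliation has regular singularities. A tautological representation is either unitary, or conjugate to the action of $\Gamma$ on a factor of the polydisk. In the first case we obtain (2).

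In the second, identify this factor with the upper half plane, with coordinate $z$. Outside a hypersurface of $X$ we have local holomorphic functions $z$ and $s$, defined up to the diagonal action of $\Lambda\subset PSL(2,\R)$, where $s$ is a first integral of $\F$. Put
$$w=\Big|\frac{z-s}{z-\bar s}\Big|^2\ \text{ if }\operatorname{Im}s>0,\qquad w=\Big|\frac{z-\bar s}{z-s}\Big|^2\ \text{ if }\operatorname{Im}s<0 .$$
This function is well defined almost everywhere, and $0\leq w\leq1$. On almost every leaf of $\L$ in $V'$ it is, outside a discrete set, locally the squared modulus of a holomorphic function. So it extends as a subharmonic function on the leaf. By Lemma \ref{stokes} it is harmonic on almost every leaf, which forces $z$ to be locally constant on these leaves. The directions of $\L$ generically span $T\F$, so $dz$ vanishes on $T\F$.

The function $z$ is not constant. Otherwise the monodromy of $s$ would fix a point of the half plane and be abelian, contrary to Lemma \ref{solvable}. Hence $\F=\Psi^*\G$, where $\Psi$ is the map to $\D^N/\Gamma$ and $\G$ is defined by $dz$. The lattice $\Gamma$ is irreducible, and $N\geq2$ because $\F$ has no rational first integral. This is case (1).

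\smallskip
Finally, (1) and (2) cannot both hold. If the two transverse projective structures agreed, their monodromy would be relatively compact in $PSL(2,\R)$, hence abelian. If they did not, their Schwarzian derivatives would differ by a non zero invariant rational quadratic differential, whose square root leads to case (a). Both situations have been excluded. \qed

\subsection{The pseudoeffective case}\label{ss:psef}
We now prove Corollary \ref{coro}.

Assume that \eqref{star} holds. By the analytic and dynamical part of \cite{To}, $\F$ has a transverse hyperbolic metric whose area form is an invariant current of full support. Its monodromy group $G$ is dense in $\Aut\D$. Moreover, apart from countably many exceptions, two points of a small transversal lie on the same leaf exactly when their developed images lie in the same orbit of $G$. The orbit relation of a countable dense subgroup of $\Aut\D$ is not amenable on any open subset of $\D$ \cite{CG,Zi}. So the assumptions of Theorem \ref{main} hold, on every smooth birational model. The last paragraph of its proof rules out case (2).

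Conversely, let $\F$ be as in case (1) of Theorem \ref{main}. Blow up $X$ so that $\Psi$ lifts locally to $\D^N$ outside a simple normal crossing divisor $D$. Let $H$ be the union of the invariant components of $D$. The saturation of $N_\F^*$ in $\Omega^1_X(\log D)$ is $N^*_\F\otimes\mathcal O(H)$. In a local generator $\omega$ of this sheaf, the pull-back of the Poincar\'e metric is $\frac i\pi e^{2\varphi}\omega\wedge\overline\omega$, with $\varphi$ {\it psh} outside $D$.

By the Schwarz lemma on punctured polydisks, logarithmic vector fields have locally bounded length for this metric. So $\varphi$ is locally bounded above outside a subset of codimension $2$, and it extends as a {\it psh} function. Thus $N^*_\F\otimes\mathcal O(H)$ is pseudoeffective. A non zero section of one of its powers would give a logarithmic $1$-form defining the foliation on a resolved cyclic cover. Such a form is closed, and this is the excluded case (a). Hence \eqref{star} holds. \qed

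\end{document}
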